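\documentclass[12pt, reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\tX}{\widetilde{X}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\can}{can}
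\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}

\title{Finiteness of Milnor fibers in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given the numerical data of a resolution of a normal isolated singularity, we study the smoothings of all singularities that share these data. We prove a local form of Matsusaka's big theorem: in any dimension, bounds on two intersection numbers of a polarized resolution confine the singularity, together with all of its deformations, to a single algebraic family. It follows that only finitely many Milnor fibers occur, up to Stein deformation. For threefolds, we show that it is enough to fix the diffeomorphism type of a polarizable resolution. Examples show that the hypotheses are needed, and that in dimension three the contact link no longer bounds the singularity.
\end{abstract}

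\maketitle

\section{Introduction}

Let $(X,0)\subset \CC^N$ be a normal isolated singularity of dimension $n\geq 2$. A small sphere around the origin cuts out its link $Y$, and the complex tangencies give $Y$ a contact structure $\xi$. If $X_t$ is a nearby fiber of a smoothing of $(X,0)$, then the part of $X_t$ inside the sphere is a Stein filling of $(Y,\xi)$, called the \emph{Milnor fiber} of the smoothing. It is well defined up to \emph{Stein deformation}, that is, up to diffeomorphisms and homotopies of the Stein structure.

A single singularity has finitely many Milnor fibers, because all of its smoothings come from one versal deformation; see \cite{Greuel}. The problem is harder when only the topology of the singularity is prescribed. The analytic structure then has moduli, invariants such as the embedding dimension jump, and special members acquire new smoothings. For surfaces, Baykur, N\'emethi and Plamenevskaya \cite{BNP} showed that the link bounds the Betti numbers of all Milnor fibers. They proved finiteness up to diffeomorphism for sandwiched singularities and left the general case open. Arbitrary Stein fillings behave very differently \cite{BVHM, BNP, Baykur}. The tools of \cite{BNP} are specific to dimension two: the formulas of Durfee and Laufer, a gauge-theoretic inequality of Stipsicz, and the description of sandwiched singularities by plane curves.

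In this article, we prove finiteness theorems in every dimension. One first has to decide what the topology of the singularity should mean. For surfaces, the oriented link and the minimal good resolution graph carry the same information \cite{Neumann}. In higher dimensions the link carries much less. For instance, all the threefolds $\{x^2+y^2+z^2+w^{2k+1}=0\}$ have link $S^5$ \cite{Brieskorn}, although their Milnor numbers are $2k$. We will therefore prescribe data on a resolution.

A resolution $\pi\colon\tX\to X$ is \emph{good} if it is an isomorphism over $X\setminus\{0\}$ and $E=\pi^{-1}(0)$ is a normal crossing divisor with smooth components $E_1,\dots,E_r$. A \emph{polarization} of it is a divisor $Z=\sum a_iE_i$, with $a_i\in\ZZ_{>0}$, such that $A=-Z$ is ample on $E$. Every singularity has a polarizable good resolution, since it can be resolved by blowups with centers over the origin. To a polarization we attach its \emph{volume} and \emph{canonical degree},
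\[
\vol(Z)=A^{n-1}\cdot Z, \qquad \can(Z)=K_{\tX}\cdot A^{n-2}\cdot Z .
\]
Let $\cS(n,v)$ be the collection of $n$--dimensional normal isolated singularities that have a polarized good resolution with $\vol(Z)\leq v$ and $\can(Z)\leq v$.

\begin{theorem}\label{thm:bounded}
For all $n\geq 2$ and $v$ there is a flat morphism $\cX\to B$ of affine schemes of finite type over $\CC$ with the following property. Every $(X,0)\in\cS(n,v)$ is isomorphic to the germ of a fiber $\cX_b$ at a point $x$, in such a way that every deformation of $(X,0)$ is induced from $(\cX,x)\to(B,b)$.
\end{theorem}

\noindent In particular, the embedding dimension, the multiplicity and the dimension of the space of first order deformations are bounded on $\cS(n,v)$. The singularities are not assumed to be Cohen--Macaulay or $\QQ$--Gorenstein. For their smoothings we obtain:

\begin{theorem}\label{thm:finite}
The smoothings of all the singularities in $\cS(n,v)$ have only finitely many Milnor fibers, up to Stein deformation.
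\end{theorem}

Both numbers can be read off from a neighborhood of $E$ with a K\"ahler form in the class $c_1(A)$, so each such symplectic plumbing accounts for finitely many Milnor fibers. When $n=2$, the resolution graph supplies a polarization and determines both numbers. Thus Theorem~\ref{thm:finite} includes the finiteness statement for surfaces that was left open in \cite{BNP}.

Our main interest is in $n\geq3$, where a new difficulty appears. Ampleness is no longer a topological condition, so the polarization may have to change with the analytic structure. The canonical class is not determined by the smooth structure either. For threefolds we can overcome both problems. Let us say that two good resolutions have the same \emph{smooth type} if there is a diffeomorphism between neighborhoods of their exceptional divisors that takes one divisor to the other.

\begin{theorem}\label{thm:threefolds}
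The normal isolated threefold singularities that have a polarizable good resolution of a given smooth type all belong to $\cS(3,v)$, for some $v$. Consequently, they have only finitely many Milnor fibers, up to Stein deformation.
\end{theorem}

\noindent Here neither a polarization nor the Chern classes are fixed. The statement becomes false if the word ``polarizable'' is omitted; see Example~\ref{ex:pagoda}.

Theorem~\ref{thm:bounded} is a local counterpart of Matsusaka's big theorem, in the form due to Koll\'ar and Matsusaka \cite{KM}. For the cone over a polarized manifold $(V,L)$, our two numbers are $L^{n-1}$ and $(K_V+L)\cdot L^{n-2}$. A general singularity, however, is not determined by its exceptional divisor and the normal bundle. There are deep boundedness results for klt singularities in terms of the normalized volume \cite{HLQ, XZ}, which bound a singularity up to degeneration to a cone. That kind of boundedness does not control Milnor fibers, as the threefolds $\{x^2+y^2+z^2+w^k=0\}$ show.

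The proof of Theorem~\ref{thm:bounded} starts by using \cite{KM} to bound each thickening $kZ$ of the exceptional divisor. By classical results of Grauert and Hironaka--Rossi \cite{Grauert62, HR}, a large enough thickening determines the singularity; Laufer \cite{Laufer} used this principle to study surface singularities with a given graph. To get one thickening and one deformation space that work for all singularities at once, we take the limit of a sequence of singularities over an ultrapower of $\CC$. This device is borrowed from de Fernex and Musta\c{t}\u{a} \cite{dFM}. We show that the limit is again an isolated singularity, and we algebraize it and its versal deformation by theorems of Artin and Elkik. For Theorem~\ref{thm:threefolds}, we recover the canonical degree from the smooth topology through the symplectic Thom conjecture, proved by Ozsv\'ath and Szab\'o \cite{OS}, and we use Zariski decompositions to find a uniform polarization.

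One might hope to replace the resolution in these results by the contact link. For Theorem~\ref{thm:bounded} this is impossible: in Example~\ref{ex:contact}, one contact $5$--manifold is the link of smoothable singularities of arbitrarily large embedding dimension. The smoothings constructed there have diffeomorphic Milnor fibers, and our methods leave the following open.

\begin{question}
Can a contact manifold of dimension at least five bound infinitely many Milnor fibers of normal isolated singularities? Does Theorem~\ref{thm:threefolds} hold for $n\geq4$ if the Chern classes are fixed along with the smooth type?
\end{question}

\smallskip
\noindent\textit{Organization of the paper:} Section~\ref{s:bounded} contains the proof of Theorem~\ref{thm:bounded}, and Theorem~\ref{thm:finite} is deduced from it in Section~\ref{s:finite}. We treat threefolds in Section~\ref{s:threefolds}. The examples in Section~\ref{s:examples} explain the role of the hypotheses.

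\section{Proof of Theorem~\ref{thm:bounded}}\label{s:bounded}

In this section, a quantity is called \emph{bounded} or \emph{uniform} if it is controlled by $n$ and $v$ alone. We rely on the following three results.

\begin{theorem}[\cite{KM}, see also {\cite[\S10.2]{Laz}}]\label{thm:KM}
For given $d$ and $c$ there is an integer $h>0$ such that $hL$ is very ample whenever $L$ is an ample divisor on a smooth complex projective variety $V$ of dimension $d$ with $L^d\leq c$ and $K_V\cdot L^{d-1}\leq c$.
\end{theorem}

Smooth projective varieties of given dimension and bounded degree have finitely many Hilbert polynomials. Hence these polarized varieties $(V,hL)$, each equipped with a bounded number of smooth divisors of bounded degree, are fibers of a family of finite type.

\begin{theorem}[{\cite[Theorem 3.8]{Artin69}}]\label{thm:Artin}
Let $\KK$ be an algebraically closed field of characteristic zero. A complete normal Noetherian local $\KK$--algebra with residue field $\KK$ and regular punctured spectrum is the completion of a local ring of a $\KK$--variety.
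\end{theorem}

\begin{theorem}[{\cite[\S IV]{Elkik}}]\label{thm:Elkik}
Every ring as in Theorem~\ref{thm:Artin} is the complete local ring of a fiber of a flat morphism of finite type $\KK$--schemes, at a point where this morphism is a formally versal deformation.
\end{theorem}

Analytic germs with isomorphic completions are isomorphic \cite{Artin68}, so $(X,0)$ is algebraic by Theorem~\ref{thm:Artin}. A polarized resolution is the blowup of the ideal $\pi_*\OO_{\tX}(-lZ)$ for suitable $l$, and this ideal has finite colength. We may therefore regard $X$ and $\tX$ as algebraic varieties.

\subsection{Bounds for the exceptional divisor}
Fix $(X,0)\in\cS(n,v)$ and a polarized good resolution with $\vol(Z)\leq v$ and $\can(Z)\leq v$.

\begin{lemma}\label{lem:numbers}
The numbers $r$, $a_i$, $A^{n-1}\cdot E_i$, $A^{n-2}\cdot E_i\cdot E_j$ and $K_{E_i}\cdot A^{n-2}$ are bounded.
\end{lemma}

\begin{proof}
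Put $d_i=A^{n-1}\cdot E_i$, $e_{ij}=A^{n-2}\cdot E_i\cdot E_j$ and $k_i=K_{\tX}\cdot A^{n-2}\cdot E_i$. Since $d_i\geq1$ and $\sum a_id_i\leq v$, the numbers $r$, $a_i$ and $d_i$ are bounded. We have $e_{ij}\geq0$ for $i\neq j$, and
\begin{equation}\label{eq:eij}
\sum_j a_je_{ij}=-d_i,
\end{equation}
so $e_{ii}<0$. By Mori's cone theorem, $K_{E_i}+nA$ is nef on the $(n-1)$--fold $E_i$. Together with adjunction, this gives
\begin{equation}\label{eq:mori}
k_i+e_{ii}=K_{E_i}\cdot A^{n-2}\geq -nd_i .
\end{equation}
Thus every $k_i$ is bounded below, and $\sum a_ik_i\leq v$ then bounds it above. Now \eqref{eq:mori} bounds $e_{ii}$ below, and \eqref{eq:eij} bounds the remaining $e_{ij}$ above.
\end{proof}

\begin{lemma}\label{lem:uniform}
There are a uniform integer $m$ and a uniform finite set of polynomials such that
\begin{enumerate}[label=(\roman*)]
\item $H^q(Z,\OO_Z(lA))=0$ for all $q>0$ and $l\geq m$;
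\item the polynomial $P_Z(l)=\chi(\OO_Z(lA))$ belongs to this finite set;
\item $\OO_{2Z}(mA)$ is very ample.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:numbers} and Theorem~\ref{thm:KM}, there is a uniform $h$ such that $H=hA$ is very ample on each $E_i$. Moreover, the tuples $(E_i,H,\{E_i\cap E_j\}_{j\neq i})$ are fibers of a family of finite type. The relation $a_iE_i=-A-\sum_{j\neq i}a_jE_j$ expresses the normal bundle of $E_i$ as a rational combination of these divisors, with finitely many possible coefficients. We draw two conclusions. First, the intersection numbers on $E_i$ formed from its Chern classes and from $E_1,\dots,E_r$ take finitely many values. Second, there is a uniform integer $c>0$ such that $cA-K_{E_i}$ and all the $cA-E_j$ are ample on $E_i$.

Choose a chain $0=D_0<D_1<\dots<D_s=2Z$ that passes through $Z$, with $D_{p+1}=D_p+E_{i(p)}$. Then $s\leq 2v$, and the sheaves $\OO_Z$ and $\OO_{2Z}$ have filtrations whose quotients are the line bundles
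\[
M_p=\OO_{E_{i(p)}}(-D_p).
\]
Take an integer $m\geq nh+(2v+1)c$. For $l\geq m$, the bundle $M_p(lA)$ is of the form $K_{E_{i(p)}}+nH+(\text{ample})$. By Kodaira vanishing it has no higher cohomology, which proves (i). The Riemann--Roch formula for the bundles $M_p(lA)$ gives (ii).

Kodaira vanishing also shows that $M_p(mA-H)$ is $0$--regular with respect to $H$. It is therefore globally generated, and $M_p(mA)$ is very ample. Let $\zeta\subset 2Z$ be a subscheme of length at most two, with ideal $I_\zeta$. The quotients of the induced filtration on $I_\zeta$ are subsheaves of colength at most two in the $M_p$. Their twists by $mA$ have vanishing $H^1$, because $M_p(mA)$ is very ample and has vanishing $H^1$. Hence $H^1(I_\zeta(mA))=0$ for all $\zeta$, which proves (iii).
\end{proof}

By (i) and the exact sequences
\[
0\longrightarrow \OO_Z((m+k)A)\longrightarrow \OO_{(k+1)Z}(mA)\longrightarrow \OO_{kZ}(mA)\longrightarrow0,
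\]
a basis of $H^0(\OO_{2Z}(mA))$ lifts compatibly to all the thickenings $kZ$. For $k\geq2$, the schemes $kZ$ and $2Z$ have the same points and the same tangent spaces. The lifted sections therefore give closed embeddings
\begin{equation}\label{eq:tower}
Z\subset 2Z\subset 3Z\subset\dots\subset\PP^M_\CC, \qquad M+1=P_Z(m)+P_Z(m+1).
\end{equation}
The Hilbert polynomial of $kZ$ is $t\mapsto\sum_{l=0}^{k-1}P_Z(mt+l)$, so it depends only on $k$ and $P_Z$.

\subsection{Finite determinacy}
We need the following version of the theorem of Grauert and Hironaka--Rossi. Note that the vanishing hypothesis is imposed on only one of the two divisors.

\begin{lemma}\label{lem:determinacy}
Let $Z\subset V$ and $Z'\subset V'$ be effective divisors in smooth complex varieties. Suppose that $k\geq2$ and
\begin{equation}\label{eq:vanishing}
H^1\big(Z',T_{V'}\otimes\OO_{Z'}(-lZ')\big)=0\quad\text{for all } l\geq k .
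\end{equation}
Then any isomorphism $kZ'\to kZ$ that takes $Z'$ isomorphically onto $Z$ extends to an isomorphism between the formal completions of $V'$ and $V$ along these divisors.
\end{lemma}

\begin{proof}
Suppose that the given map has been extended to a morphism $\phi\colon lZ'\to V$, where $l\geq k$. As $V$ is smooth, $\phi$ extends locally to $(l+1)Z'$. The obstruction to a global extension lies in $H^1(Z',\phi^*T_V\otimes\OO_{Z'}(-lZ'))$. Since $k\geq2$, we have $\Omega_V|_Z=\Omega_{kZ}|_Z$, and similarly for $V'$. Hence $\phi^*T_V|_{Z'}\cong T_{V'}|_{Z'}$, and the obstruction vanishes.

By induction we get a morphism from the completion of $V'$ to $V$. The pullback of a local equation of $Z$ generates the ideal of $Z'$ modulo its square, so it generates this ideal. Thus $lZ'$ maps to $lZ$ for every $l$. These maps are isomorphisms, because they induce isomorphisms $\OO_Z(-pZ)\to\OO_{Z'}(-pZ')$ for all $p\geq0$.
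\end{proof}

\subsection{The limit of a sequence of singularities}
Fix a nonprincipal ultrafilter on the positive integers. A statement holds \emph{for almost all} $j$ if the set of such $j$ belongs to the ultrafilter. Let $\KK$ be the ring of sequences of complex numbers, modulo equality for almost all $j$. It is an algebraically closed field of characteristic zero.

We recall how to pass between $\KK$ and $\CC$. A finite collection of finite type $\KK$--schemes, morphisms and coherent sheaves has a model over a finitely generated $\QQ$--subalgebra $\Lambda\subset\KK$. Represent the generators of $\Lambda$ by sequences. Since $\Lambda$ is finitely presented, their $j$th terms define a homomorphism $s_j\colon\Lambda\to\CC$ for almost all $j$. Base change along $s_j$ gives the \emph{$j$th specialization} of our objects. A nonzero element of $\Lambda$ has nonzero image under almost all $s_j$, so almost all $s_j$ land in any given dense open subset of $\Spec\Lambda$. Consequently, a constructible property in the sense of \cite[IV, \S9]{EGA} holds over $\KK$ if and only if it holds for almost all specializations. In the other direction, any sequence of complex points of a finite type $\QQ$--scheme consists, for almost all $j$, of the specializations of one $\KK$--point.

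Now let $(X_j,0)$ be a sequence in $\cS(n,v)$, with polarized resolutions $(\tX_j,Z_j)$ and embeddings \eqref{eq:tower}. By Lemma~\ref{lem:uniform}(ii), the polynomial $P_{Z_j}$ is the same for almost all $j$. For each $k$, almost all the subschemes $kZ_j$ are thus points of one Hilbert scheme, which is of finite type over $\QQ$. They are the specializations of a closed subscheme $T_k\subset\PP^M_\KK$. The following properties are constructible, for each value of $k$, and they hold for the $kZ_j$. Hence they hold for the $T_k$.
\begin{enumerate}[label=(\alph*)]
\item $T_1$ is connected of pure dimension $n-1$, and $T_k\subset T_{k+1}$.
\item If $\cJ_k$ is the ideal of $T_1$ in $T_k$, then $\cJ_k^l$ is the ideal of $T_l$ in $T_k$ for $1\leq l\leq k$.
\item $\cL=\cJ_2$ is an ample invertible sheaf on $T_1$, and multiplication gives isomorphisms $\cL^{\otimes k}\to\cJ_{k+1}^k$.
\item The Zariski tangent spaces of $T_2$ at closed points have dimension at most $n$.
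\end{enumerate}
By (a) and (b), the union of the $T_k$ is a Noetherian formal scheme $\fT$, with an ideal of definition $\cJ$ that cuts out $T_1$. By (c), $\cJ$ is invertible, so the local rings of $\fT$ at closed points have dimension $n$. By (d), they are regular.

\begin{lemma}\label{lem:algebraize}
There are a flat morphism $\cX'\to B'$ of affine $\KK$--schemes of finite type, a closed point $x$ of a fiber $X'$, and a projective birational morphism $\tX'\to X'$ such that
\begin{enumerate}[label=(\roman*)]
\item $X'$ is a normal variety, and $\cX'\to B'$ is formally versal at $x$;
\item $\tX'$ is smooth, and $\tX'\to X'$ is an isomorphism over $X'\setminus\{x\}$;
\item the fiber over $x$ is the support of a divisor $Z'$ with compatible isomorphisms $kZ'\cong T_k$ for all $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first contract $T_1$; compare \cite{Artin70}. Put $R=H^0(\fT,\OO_\fT)$ and $I_l=H^0(\fT,\cJ^l)$. The ring $R$ is complete for the filtration $\{I_l\}$. By Serre vanishing, $H^1(T_1,\cL^{\otimes l})=0$ for large $l$, and so
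\[
I_l/I_{l+1}=H^0(T_1,\cL^{\otimes l})\quad\text{for large } l .
\]
Thus $\bigoplus_l I_l/I_{l+1}$ is a subalgebra of finite codimension in the section ring of $\cL$, and it is finitely generated. Its degree zero part is local and Artinian, since $T_1$ is connected. It follows that $R$ is a complete Noetherian local ring with residue field $\KK$, and that the ideals $I_l$ define its adic topology.

For large $l$ the sheaf $\cL^{\otimes l}$ is globally generated, so $I_l$ generates $\cJ^l$. Hence $\fT$ is a proper formal scheme over $R$, and $\cJ$ is ample on it. By Grothendieck's algebraization theorem \cite[III, 5.4.5]{EGA}, $\fT$ is the completion of a projective $R$--scheme $V$ along its closed fiber. The ideal $\cJ$ comes from a relatively ample invertible ideal on $V$ that cuts out the closed fiber as a set. The scheme $V$ is regular and connected, and $H^0(V,\OO_V)=R$, so $R$ is a normal domain. Away from the closed fiber, $\cJ$ is both trivial and relatively ample. There the map $V\to\Spec R$ is finite, and therefore an isomorphism. We conclude that the punctured spectrum of $R$ is regular, and that $V=\operatorname{Proj}\bigoplus_lI_l$ is the blowup of $I_l$ for a sufficiently divisible $l$.

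Theorems~\ref{thm:Artin} and~\ref{thm:Elkik} now give a flat family $\cX'\to B'$, formally versal at a point $x$ of a fiber $X'$, with $\widehat\OO_{X',x}\cong R$. After shrinking, we may assume that $\cX'$ and $B'$ are affine, and that $X'$ is a normal variety which is smooth away from $x$. The ideal $I_l$ has finite colength, so it comes from an ideal on $X'$ cosupported at $x$. Let $\tX'$ be the blowup of this ideal. Blowups commute with the flat base change $\Spec R\to X'$, which gives (ii) and (iii).
\end{proof}

\subsection{Back to the complex numbers}
We mark the $j$th specializations of the objects in Lemma~\ref{lem:algebraize} by a subscript $j$.

\begin{lemma}\label{lem:iso}
For almost all $j$, the germs $(X'_j,x_j)$ and $(X_j,0)$ are isomorphic.
\end{lemma}

\begin{proof}
Choose $\Lambda$ so that the model of $\tX'$ is smooth over $\Lambda$, the model of $Z'$ is flat and projective, and $\OO_{Z'}(-Z')$ is relatively ample. By relative Serre vanishing and base change, there is a single $k\geq2$ for which \eqref{eq:vanishing} holds on every fiber of the model. In particular, it holds for $Z'_j\subset\tX'_j$ for almost all $j$.

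With this $k$ fixed, the isomorphism $kZ'\cong T_k$ specializes to isomorphisms $kZ'_j\cong kZ_j$ that take $Z'_j$ onto $Z_j$. By Lemma~\ref{lem:determinacy}, the completions of $\tX'_j$ and $\tX_j$ along their exceptional divisors are isomorphic. For almost all $j$, the map $\tX'_j\to X'_j$ is a resolution of a normal variety. The theorem on formal functions then gives $\widehat\OO_{X'_j,x_j}\cong\widehat\OO_{X_j,0}$, and the analytic germs are isomorphic by \cite{Artin68}.
\end{proof}

\begin{lemma}\label{lem:versal}
For almost all $j$, the family $\cX'_j\to B'_j$ is formally versal at $x_j$.
\end{lemma}

\begin{proof}
Let $(Q,\fm)$ be the local ring of $B'$ at the image of $x$, and let $O=\OO_{X',x}$. The Kodaira--Spencer class of the family gives maps between finite-dimensional cotangent cohomology groups,
\[
\kappa^i\colon \Ext^i_Q(\mathbb{L}_{Q/\KK},\KK)\longrightarrow \Ext^{i+1}_O(\mathbb{L}_{O/\KK},O),\qquad i=0,1 .
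\]
Here $\kappa^0$ is the usual Kodaira--Spencer map. The map $\kappa^1$ sends a square zero extension of $Q$ by $\KK$ to the obstruction to lifting the family over it.

The family is formally versal if and only if $\kappa^0$ is surjective and $\kappa^1$ is injective. Sufficiency is the standard smoothness criterion \cite[\S2.3]{Sernesi}, and versality clearly makes $\kappa^0$ surjective. To see that it makes $\kappa^1$ injective, take an extension of $Q$ with zero obstruction. It is pulled back from an extension $Q_1\to Q/\fm^p$ for some $p$, and the family over $Q/\fm^p$ lifts to $Q_1$. By versality, $Q\to Q/\fm^p$ lifts to $Q_1$, so the original extension splits.

Now choose $\Lambda$ so that the model of $\cX'\to B'$ is a flat morphism of flat $\Lambda$--schemes, and the model of $X'$ is smooth away from the section $x$. The cotangent complexes and the Kodaira--Spencer class then commute with base change on $\Lambda$. In the relevant degrees, these complexes are represented by finite free modules. By generic freeness, after we invert one element of $\Lambda$, the four $\Ext$ groups and the kernels and cokernels of $\kappa^0,\kappa^1$ become free $\Lambda$--modules whose formation commutes with base change. Hence the criterion is satisfied by almost all specializations.
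\end{proof}

We can now finish the proof.

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Say that a flat family \emph{covers} a singularity if the singularity is the germ of a complex fiber and all of its deformations are induced from the germ of the family. A formally versal family covers its central germ. Indeed, it is induced from Grauert's semiuniversal deformation \cite{Grauert72} by a holomorphic map of bases. This map is smooth, because it is formally smooth, and so it has a section.

Given a sequence $(X_j,0)$ in $\cS(n,v)$, Lemmas~\ref{lem:iso} and~\ref{lem:versal} show that $\cX'_j\to B'_j$ covers $(X_j,0)$ for almost all $j$. A flat model of $\cX'\to B'$ over $\Lambda$ is a morphism of affine schemes of finite type over $\QQ$. After extending scalars to $\CC$, it contains these families as its restrictions to the fibers over the points $s_j$. So this one morphism covers infinitely many terms of the sequence.

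Up to isomorphism, there are only countably many flat morphisms of affine $\QQ$--schemes of finite type. List them as $F_1,F_2,\dots$. If no finite number of them covered all of $\cS(n,v)$, we could choose $(X_j,0)$ that is not covered by any of $F_1,\dots,F_j$. Each $F_i$ would then cover only finitely many terms of this sequence, a contradiction. We take $\cX\to B$ to be the disjoint union of finitely many $F_i$ that cover $\cS(n,v)$, with scalars extended to $\CC$.
\end{proof}

\section{Proof of Theorem~\ref{thm:finite}}\label{s:finite}

Milnor radii need not be uniform in a family. We avoid this issue by treating the center and the radius of the ball as additional parameters. Let $\cX\to B$ be a flat morphism of affine schemes of finite type over $\CC$, and embed $\cX$ as a closed subscheme of $B\times\CC^N$. For $b\in B(\CC)$, $p\in\CC^N$ and $\epsilon>0$, put
\[
W(b,p,\epsilon)=\{z\in\cX_b \ :\ |z-p|\leq\epsilon\}.
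\]
Let $\Omega$ be the set of triples $(b,p,\epsilon)$ for which $\cX_b$ is smooth at all points of $W(b,p,\epsilon)$ and is transverse to the sphere $|z-p|=\epsilon$. For such a triple, $W(b,p,\epsilon)$ is a Stein domain with the strictly plurisubharmonic function $|z-p|^2/\epsilon^2$.

\begin{lemma}\label{lem:semialgebraic}
The domains $W(b,p,\epsilon)$, for $(b,p,\epsilon)\in\Omega$, fall into finitely many Stein deformation classes.
\end{lemma}

\begin{proof}
By the Tarski--Seidenberg theorem, $\Omega$ is semialgebraic. It is therefore a finite union of connected smooth manifolds; let $\Sigma$ be one of them. By flatness, $\cX\to B$ is a smooth morphism at every smooth point of a fiber. Near such a point, $\cX$ is cut out in $B\times\CC^N$ by polynomials whose differentials in the variables $z$ are independent. Thus the domains $W(b,p,\epsilon)$ with $(b,p,\epsilon)\in\Sigma$ form a smooth submanifold with boundary in $\Sigma\times\CC^N$. Its projection to $\Sigma$ is a proper submersion, and by transversality so is the restriction to the boundary. By Ehresmann's theorem, the projection is a fiber bundle. The complex structures and the plurisubharmonic functions on the fibers vary smoothly, so any path in $\Sigma$ gives a Stein deformation.
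\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Apply Lemma~\ref{lem:semialgebraic} to the family of Theorem~\ref{thm:bounded}. A singularity in $\cS(n,v)$ is the germ of some $\cX_b$ at a point $p$, and any of its smoothings is induced by a holomorphic germ $\beta\colon(\CC,0)\to(B,b)$. Up to Stein deformation, the Milnor fiber does not depend on the embedding used to define it. It is therefore $W(\beta(t),p,\epsilon)$ for $0<|t|\ll\epsilon\ll1$, and this triple belongs to $\Omega$.
\end{proof}

\section{Proof of Theorem~\ref{thm:threefolds}}\label{s:threefolds}

Consider all polarizable good resolutions of threefold singularities with a given smooth type. A diffeomorphism that matches two exceptional divisors also matches their components. There are finitely many ways to orient the ambient manifold and the components. After dividing the resolutions into finitely many classes, we may thus assume that they are all identified with one of them by diffeomorphisms that preserve these orientations. The orientations of the double curves and the Euler classes of the normal bundles are then preserved as well. We call a number or a cohomology class \emph{fixed} if it is the same for all resolutions under these identifications.

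Choose a component $S=E_i$. It is a smooth projective surface. Let $K$ be its canonical class, let $L=-E_i|_S$, and let $C_1,\dots,C_p$ be the components of the curves $E_i\cap E_j$ for $j\neq i$. The classes $L$ and $C_\alpha$ are fixed. By adjunction, the numbers $K\cdot C_\alpha$ are fixed. So are $K^2$ and $\chi(\OO_S)$, which are determined by the Euler characteristic and the signature of $S$. If $\sum a_jE_j$ is a polarization, then its restriction to $S$ shows that
\begin{equation}\label{eq:ample}
L-\sum_\alpha t_\alpha C_\alpha \ \text{ is ample, where } t_\alpha=a_j/a_i \text{ for } C_\alpha\subset E_j .
\end{equation}
The coefficients $t_\alpha$ depend on the resolution, and for now we have no control over them.

\subsection{A fixed nef and big class}
We construct the Zariski decomposition of $L$ in a way that uses only fixed data; compare \cite{Bauer}. Consider the rational polyhedron
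\[
\Big\{t\in\RR_{\geq0}^p\ :\ \Big(L-\sum_\alpha t_\alpha C_\alpha\Big)\cdot C_\beta\geq0\ \text{ for all }\beta\Big\}.
\]
It is fixed, and it is nonempty by \eqref{eq:ample}. Since $C_\alpha\cdot C_\beta\geq0$ for $\alpha\neq\beta$, it is closed under taking coordinatewise minima. It therefore has a least element $t^0$, which is a vertex and hence rational. Clearing denominators in $L-\sum t^0_\alpha C_\alpha$, we get a fixed integral combination $P$ of $L$ and the $C_\alpha$.

By \eqref{eq:ample} and the minimality of $t^0$, on each of our surfaces we can write
\begin{equation}\label{eq:P}
P=G+F,
\end{equation}
where $G$ is an ample $\QQ$--divisor and $F$ is a nonnegative rational combination of the $C_\alpha$. So $P\cdot\Gamma>0$ for every irreducible curve $\Gamma$ other than the $C_\alpha$. As $P\cdot C_\alpha\geq0$ by construction, $P$ is nef, and $P^2>0$.

Call $C_\alpha$ a \emph{null curve} if $P\cdot C_\alpha=0$. By the Hodge index theorem, the null curves have a negative definite intersection matrix. Hence there is a fixed integral combination $\Theta$ of them such that
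\begin{equation}\label{eq:Theta}
\Theta\cdot C_\alpha<0\quad\text{and}\quad (K-\Theta)\cdot C_\alpha>0\qquad\text{for every null curve } C_\alpha .
\end{equation}
If there are no null curves, we put $\Theta=0$.

\subsection{The canonical degree is a smooth invariant}
The theorem of Ozsv\'ath and Szab\'o \cite{OS} says that a connected symplectic surface in a closed symplectic $4$--manifold has the least genus among the smoothly embedded connected oriented surfaces in its homology class.

\begin{lemma}\label{lem:thom}
The numbers $K\cdot P$ and $K\cdot L$ are fixed.
\end{lemma}

\begin{proof}
On each of our surfaces, $mP-\Theta$ is ample for all large $m$. Indeed, once $mG-\Theta$ is ample, \eqref{eq:P} shows that $mP-\Theta$ is positive on all irreducible curves other than the $C_\alpha$. For large $m$ it is also positive on the $C_\alpha$, by \eqref{eq:Theta}, and it has positive square. So the Nakai--Moishezon criterion applies.

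Given two of our surfaces, choose $m$ and $q>0$ so that $D=q(mP-\Theta)$ is very ample on both. Smooth members of the two linear systems represent the same homology class in the same oriented smooth $4$--manifold. Each of them minimizes the genus, so their genera are equal. By adjunction, $K\cdot D$ is the same on both surfaces. Since the numbers $K\cdot C_\alpha$ are fixed, so is $K\cdot P$, and then so is $K\cdot L$.
\end{proof}

\subsection{A uniform ample class}
The integer $m$ in the last proof depends on the surface. Adding the canonical class removes this dependence.

\begin{lemma}\label{lem:H}
There is an integer $m>0$ such that $H=K+mP-\Theta$ is ample on all of our surfaces.
\end{lemma}

\begin{proof}
All intersection numbers among $K$, $P$ and $\Theta$ are now fixed. By Riemann--Roch, there is a fixed $m_0>0$ with $\chi(K+m_0P-\Theta)>0$. The divisor $\Theta-m_0P$ has negative intersection with the nef class $P$, so it has no sections. By Serre duality, it follows that there is an effective divisor $D\in|K+m_0P-\Theta|$. The numbers $c=P\cdot D$ and $\theta=-\Theta^2$ are fixed.

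Let $m>m_0$, and let $\Gamma\subset S$ be an irreducible curve. If $\Gamma$ is a null curve, then $H\cdot\Gamma>0$ by \eqref{eq:Theta}. Otherwise $P\cdot\Gamma\geq1$. If $\Gamma$ is not a component of $D$, then
\[
H\cdot\Gamma=D\cdot\Gamma+(m-m_0)P\cdot\Gamma>0 .
\]
If $\Gamma$ is a component of $D$, then $P\cdot\Gamma\leq c$. Suppose first that $\Theta\neq0$, and put $x=\Theta\cdot\Gamma$. The classes $P$ and $\Theta$ are orthogonal, so the Hodge index theorem gives
\[
\Gamma^2\leq \frac{c^2}{P^2}-\frac{x^2}{\theta}.
\]
Using $K\cdot\Gamma\geq-2-\Gamma^2$, we obtain
\[
(K-\Theta)\cdot\Gamma\ \geq\ -2-\frac{c^2}{P^2}+\frac{x^2}{\theta}-x\ \geq\ -2-\frac{c^2}{P^2}-\frac{\theta}{4}.
\]
If $\Theta=0$, the same final bound holds, with $\theta=0$. Thus $H\cdot\Gamma>0$ as soon as $m>2+c^2/P^2+\theta/4$. Finally, $H^2>0$ when $m$ exceeds a fixed bound. The lemma follows from the Nakai--Moishezon criterion.
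\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threefolds}]
The numbers $H^2$, $K\cdot H$ and $H\cdot C_\alpha$ are fixed. By Theorem~\ref{thm:KM}, for some fixed $h$ the tuples $(S,hH,C_1,\dots,C_p)$ are fibers of a smooth projective family over a scheme $B_i$ of finite type. The class $L$ is a rational combination of $H$, $K$ and the $C_\alpha$ with fixed coefficients. Hence, for each $a=(a_1,\dots,a_r)\in\ZZ_{>0}^r$, the classes $-\sum_ja_jE_j|_S$ are the restrictions of one $\QQ$--line bundle on this family. Let $U_i(a)\subset B_i$ be the Zariski open set over which that bundle is ample.

We do this for every component $E_i$, and put
\[
U(a)=U_1(a)\times\dots\times U_r(a)\subset B_1\times\dots\times B_r .
\]
Each of our resolutions gives a point of the product. This point lies in $U(a)$ exactly when $\sum a_jE_j$ is a polarization, so it lies in some $U(a)$. Since the product is Noetherian, the union of all the open sets $U(a)$ is the union of finitely many of them. Therefore every one of our resolutions has a polarization $Z$ whose coefficients belong to one finite list.

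Write $L_i=-E_i|_{E_i}$ and $A=-Z$. Then
\[
\vol(Z)=\sum_i a_i\,(A|_{E_i})^2,\qquad \can(Z)=\sum_i a_i\,(K_{E_i}+L_i)\cdot A|_{E_i}.
\]
By Lemma~\ref{lem:thom}, both numbers are fixed once the coefficients of $Z$ are given. So all the singularities lie in one $\cS(3,v)$, and Theorem~\ref{thm:finite} applies.
\end{proof}

\section{Examples}\label{s:examples}

\begin{example}
Both bounds in the definition of $\cS(n,v)$ are needed. The minimal resolution of the surface singularity $A_k$ has trivial canonical class, so $\can(Z)=0$ for every polarization, while the Milnor number is $k$. The singularity $\{x^2+y^{2g+1}+z^{4g+2}=0\}$ is resolved by a single curve $E$ of genus $g$ with $E\cdot E=-1$. Here $\vol(E)=1$, while the Milnor number is $2g(4g+1)$.
\end{example}

\begin{example}\label{ex:pagoda}
For $k\geq2$, the threefold $\{xy=z^2-w^{2k}\}$ has a small resolution whose exceptional set is a rational curve with normal bundle $\OO\oplus\OO(-2)$ \cite{Reid}. Blowing up this curve gives a good resolution. Its exceptional divisor is the projectivization of $\OO\oplus\OO(-2)$, and its normal bundle is the tautological one. Thus the smooth type is independent of $k$, while the Milnor number is $2k-1$. The conormal bundle of the exceptional divisor is nef but not ample, so these resolutions are not polarizable.
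\end{example}

\begin{example}\label{ex:contact}
Different threefold singularities can have contactomorphic links; see \cite{Boyer} for toric examples. We construct an unbounded family of smoothable singularities with this property.

The family $\{xy=z(z^2-t^2)\}$ is a smoothing of the surface singularity $A_2$, and it has a simultaneous resolution with fibers $S_t$. The surface $S_0$ contains two exceptional curves $C_1$ and $C_2$, and $S_t$ is affine for $t\neq0$. For $q\geq1$, take a line bundle on the resolved family with degree $1$ on $C_1$ and degree $q$ on $C_2$. Let $L_t$ be its restriction to $S_t$, and put
\[
X_q=\Spec\bigoplus_{k\geq0}H^0(S_0,L_0^{\otimes k}).
\]
This normal threefold is obtained from the total space of $L_0^{-1}$ by contracting $C_1\cup C_2$ in the zero section, so it has an isolated singularity. Since $A_2$ is rational, nef line bundles on $S_0$ are globally generated and have vanishing $H^1$, and the above ring is generated in degrees $0$ and $1$ \cite{Lipman}. In particular, $H^0(S_0,L_0)$ surjects onto $H^0(C_2,L_0)$. Thus the embedding dimension of $X_q$ is at least $q+1$.

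The vanishing of $H^1$ also shows that all sections of $L_0^{\otimes k}$ extend over the family. So $X_q$ has a smoothing whose fiber over $t\neq0$ is the total space of $L_t^{-1}$. Embed the fibers by $x,y,z$ and generating sections $s_1,\dots,s_N$. The Milnor fiber $W_q$ is then a sublevel set of
\[
\rho+\sum_i|s_i|^2,\qquad \rho=|x|^2+|y|^2+|z|^2 .
\]
The second term is a Hermitian norm on the fibers of $L_t^{-1}$. Hence the critical points of this function are those of $\rho$ on the zero section, with the same indices. After a small perturbation of $\rho$, these indices are at most $2$, so the $6$--dimensional Stein domain $W_q$ is subcritical.

As a smooth manifold, $W_q$ is a disc bundle over the Milnor fiber of $A_2$, so it is a ball with two $2$--handles. Its first Chern class takes the values $-1$ and $-q$ on the handles, and handle slides change these values to $1$ and $0$. In dimension six, the attaching circles are unknotted and unlinked, and the framings are determined by $c_1$ modulo $2$. Therefore all the $W_q$ are diffeomorphic by maps that preserve $c_1$. On these manifolds, $c_1$ determines the almost complex structure up to homotopy. Subcritical Weinstein structures in dimension at least six with homotopic almost complex structures are Weinstein homotopic \cite[Chapter 14]{CE}. It follows that the links of all the $X_q$ are contactomorphic.
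\end{example}

\end{document}
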